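\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\PG}{\mathrm{PG}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\title{The Existence of Parallelisms in Finite Projective Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When can the $t$-subspaces of $\PG(d,q)$ be partitioned into spreads? It is necessary that $t+1$ divides $d+1$. We prove that this is sufficient, for every $q$, when $t=1$, and also, for every $q$ and every $t$, when $(d+1)/(t+1)$ exceeds an absolute constant. In all the remaining cases we construct a set of pairwise disjoint spreads whose size is within a factor $4q$ of the upper bound.
\end{abstract}

\section{Introduction}

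A \emph{$t$-spread} of $\PG(d,q)$ is a set of $t$-subspaces which partitions the points. It exists exactly when $t+1$ divides $d+1$. Two spreads are \emph{disjoint} if they have no member in common, and a \emph{$t$-parallelism} is a partition of all the $t$-subspaces into spreads. If $R$ is the number of $t$-subspaces through a point, then there are at most $R$ pairwise disjoint $t$-spreads, and equality means a parallelism. The analogous partition of the subsets of a finite set always exists, by Baranyai's theorem~\cite{Bar}.

Much less is known for subspaces. A 1-parallelism of $\PG(3,q)$ was found by Denniston~\cite{Den} and by Beutelspacher~\cite{Beu}, who also covered $d=2^i-1$. Baker~\cite{Bak} settled all odd $d$ for $q=2$. Xu and Feng~\cite{XF} reduced the case of lines to a property of $\PG(3,q)$, and in this way settled all odd $d$ for $q\in\{3,4,8,16\}$. For $d>t>1$, the only parameters for which we know of an earlier parallelism are those of the planes of $\PG(5,2)$~\cite{Sar}.

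Etzion~\cite{Etz} therefore asked how many pairwise disjoint $t$-spreads can be found. He obtained two for every $q$, and $2^{t+1}-1$ for $q=2$. Zhang and Zhou~\cite{ZZ} improved this to more than $\frac{q^{t+1}-1}{q^{d+1}-1}R$, which is a fraction of about $q^{t-d}$ of the upper bound. We prove the following for every prime power $q$ and all $d>t\ge1$ such that $t+1$ divides $d+1$.
\begin{itemize}
\item If $t=1$, then a parallelism exists (Theorem~\ref{thm:lines}).
\item There are always more than $R/(4q)$ pairwise disjoint $t$-spreads (Theorem~\ref{thm:all}).
\item If $d+1\ge m_0(t+1)$, then a parallelism exists. Here $m_0$ is a constant which depends on neither $q$ nor $t$ (Theorem~\ref{thm:main}).
\end{itemize}

Two known tools are used throughout: the parallel classes of lifted rank-metric codes~\cite{ES,Etz}, and net replacement in a Desarguesian spread, which goes back to Andr\'e~\cite{And}. For lines we follow the reduction of Xu and Feng, and our contribution is its base case for all $q$. The third result is proved by absorption. The ideas of local decoding, and of splitting and eliminating the terms of a signed design, come from the work of Keevash~\cite{Kee} and of Keevash, Sah, and Sawhney~\cite{KSS}. Their existence theorems are not used.

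The paper is arranged as follows. Section~\ref{sec:prelim} contains the notation and the basic tools. Section~\ref{sec:lines} deals with lines, and Section~\ref{sec:all} gives the general lower bound. In Section~\ref{sec:trades} we break signed sums of subspaces into small exchanges. These are used in Section~\ref{sec:mult} to find spreads which contain each subspace a prescribed large number of times. In Section~\ref{sec:main} such spreads are lifted to a parallelism. Section~\ref{sec:concl} lists what remains open.

\section{Subspaces, liftings, and switches}
\label{sec:prelim}

From now on we use vector dimensions $n=d+1$ and $k=t+1\ge2$, where $k\mid n$. A \emph{point} is a one-dimensional subspace, a \emph{block} is a $k$-dimensional subspace, and $\cG_q(n,k)$ is the set of blocks of $\F_q^n$. Put
\[
Q=q^k,\qquad F=\F_Q,\qquad K=\frac{Q-1}{q-1},\qquad R_n=|\cG_q(n-1,k-1)|<4q^{(k-1)(n-k)} .
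\]
A block has $K$ points, and a point of $\F_q^n$ lies in $R_n$ blocks. A \emph{partial spread} is a set of blocks no two of which share a point.

A \emph{signed sum} $z$ is a list of \emph{terms} $\pm W$, where each $W$ is a block. In equations, signed sums and sets of blocks are read as integer functions on the blocks. For any function $z$ on the blocks let
\[
\partial z(p)=\sum_{W\ni p}z(W),\qquad \|z\|=\max_W|z(W)| .
\]
A \emph{trade} is a signed sum with $\partial z=0$. A \emph{switch} is a trade $I-J$ in which $I$ and $J$ are partial spreads. If a spread contains the \emph{negative part} $J$, then we can \emph{perform} the switch: replacing $J$ by $I$ gives a spread again.

If $V$ is a vector space over $F$, its one-dimensional $F$-subspaces form the Desarguesian spread $\D_V$. We call them \emph{cells}. Dimensions and points always refer to $\F_q$. If $\partial z$ is constant on each cell, let $\widehat z$ be the unique signed sum of cells, without cancelling terms, with $\partial\widehat z=\partial z$. No point lies in more terms of $\widehat z$ than of $z$. A set of points, a block, or a partial spread is \emph{scattered} if its points lie in distinct cells. Since $F^*/\F_q^*$ is regular on the points of each cell, we have the following form of net replacement.

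\begin{lemma}\label{lem:andre}
If $W$ is a scattered block, then its $K$ multiples $aW$, $a\in F^*/\F_q^*$, minus the $K$ cells which meet $W$, form a switch $\tau_W$. If $P$ is a scattered partial spread, then $\D_V+\sum_{W\in P}\tau_W$ is a spread which contains $P$.
\end{lemma}

Let $V=X\oplus Y$, with $\dim X=x$ and $\dim Y=y$, and let $\pi:V\to Y$ be the projection. The image of a subspace under $\pi$ is its \emph{shadow}. A block $W$ is \emph{transversal} if $W\cap X=0$.

\begin{lemma}[\cite{ES,Etz}]\label{lem:class}
Let $x\ge k$ and let $A$ be a block of $Y$. The blocks with shadow $A$ can be partitioned into $\lambda=q^{x(k-1)}$ \emph{classes over $A$}, each of which has $q^x$ blocks and partitions the points of $\pi^{-1}(A)\setminus X$.
\end{lemma}
\begin{proof}
These blocks are the graphs of the linear maps $A\to X$. Identify $X$ with $\F_{q^x}$, fix an injective linear map $\iota:A\to X$, and take the cosets of $\{a\iota:a\in\F_{q^x}\}$.
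\end{proof}

One such partition is fixed for every $A$. We also need two standard facts. The first is Chernoff's bound: if $Z$ is a sum of independent $\{0,1\}$-variables, $\mathbb EZ\le u$, and $0<\epsilon\le1$, then $\Pr(|Z-\mathbb EZ|\ge\epsilon u)\le2e^{-\epsilon^2u/3}$. The second is the following.

\begin{lemma}\label{lem:hall}
Suppose that the vertices of a graph form $j$ parts of size $r$, and that all degrees are at most $r/(2j)$. Then the vertices can be partitioned into $r$ independent sets, each with one vertex in every part.
\end{lemma}
\begin{proof}
Add the parts one at a time. The bipartite graph which joins each of the $r$ current sets to the vertices of the next part that may be added to it has minimum degree at least $r/2$. By Hall's theorem it has a perfect matching.
\end{proof}

\section{A construction for $k=2$}
\label{sec:lines}

In this section blocks are lines. Following Xu and Feng~\cite{XF}, we say that a space has \emph{property E} if it has a \emph{special} spread $P$ and a multiset of spreads, each with exactly one line of $P$, such that each line of $P$ is in $q^2+q$ of them and each other line is in $q^2$ of them.

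\begin{lemma}\label{lem:E}
The space $\F_q^4$ has property E for every $q$.
\end{lemma}
\begin{proof}
We work in $F^2$. The special spread is the Desarguesian spread $\D$. Put $L_\infty=0\times F$ and $L(a,b)=\{(u,au+bu^q):u\in F\}$. The lines $L(a,b)$, $a,b\in F$, are all the lines disjoint from $L_\infty$, and $L(a,b)\in\D$ exactly when $b=0$. For $b\neq0$,
\[
S_b=\{L_\infty\}\cup\{L(a,b):a\in F\}
\]
is a spread whose only special line is $L_\infty$. Let $S_b'$ be its image under $(u,v)\mapsto(v,u)$. Let $B$ be a set of representatives of the $q+1$ cosets of $\F_q^*$ in $F^*$. We take three families.
\begin{enumerate}
\item For each $L\in\D\setminus\{L_\infty\}$, the images of all the $q^2-1$ spreads $S_b$ under one element of $\mathrm{GL}_2(F)$ which maps $L_\infty$ to $L$.
\item For each $b\in B$ and $c\in F$, the image of $S'_b$ under $\phi_c:(u,v)\mapsto(u,v+cu)$.
\item For each $b\in B$, $q$ copies of $S_{b^{-q}}$.
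\end{enumerate}
Each of these spreads has one special line. The line $L_\infty$ occurs $q(q+1)$ times, and every other special line occurs $(q^2-1)+(q+1)=q^2+q$ times.

A line outside $\D$ is disjoint from $q^2-q$ special lines. So the first family contains it $q^2-q$ times if it meets $L_\infty$, and $q^2-q-1$ times otherwise. The non-special lines of the second family are the images under the maps $\phi_c$ of
\[
L'(a,b)=\{(av+bv^q,v):v\in F\},\qquad a\in F,\ b\in B .
\]
Put $\Delta=a^{q+1}-b^{q+1}\in\F_q$.

\smallskip\noindent{\bf Case 1:} $\Delta=0$. The map $v\mapsto av+bv^q$ has rank one, and $L'(a,b)$ meets $L_\infty$. By the choice of $B$, exactly one $\F_q^*$-multiple of each map of rank one occurs. Hence each pair (kernel, image) occurs once. There are $q$ lines with a given point on $L_\infty$ and a given one-dimensional projection on the first coordinate, and the $q^2$ maps $\phi_c$ permute them transitively. So the second family contains each of them $q$ times, and the total is $q^2$.

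\smallskip\noindent{\bf Case 2:} $\Delta\ne0$. Then $L'(a,b)=L(a^q/\Delta,-b/\Delta)$, and its images are all the lines $L(a',-b/\Delta)$, once each. Every $b'\in F^*$ is uniquely $-b/\Delta$ with $b\in B$ and $\Delta\in\F_q^*$. The equation $a^{q+1}=\Delta+b^{q+1}$ has $q+1$ solutions, unless $b'=b^{-q}$, when it has one. In the latter case the third family supplies $q$ more copies of $L(a',b')$. The total is always $(q^2-q-1)+(q+1)=q^2$.
\end{proof}

The passage from property E of $\PG(3,q)$ to parallelisms is due to Xu and Feng~\cite{XF}. We include a proof.

\begin{lemma}\label{lem:rec}
Let $V=X\oplus Y$ with $\dim X=2$. If $Y$ has property E, then $V$ has a parallelism and has property E.
\end{lemma}
\begin{proof}
Let $P$ be the special spread of $Y$ and let $\mathcal S$ be the multiset. A line of $V$ other than $X$ either lies in exactly one space $\pi^{-1}(A)$, $A\in P$, or is transversal with a shadow which is not in $P$. There are $q^2$ classes over each line of $Y$.

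Take a parallelism of each four-dimensional space $\pi^{-1}(A)$, $A\in P$, which exists by~\cite{Beu,Den}. The union over $A$ of the spreads which contain $X$ is a spread of $V$. Match the other $q^2+q$ spreads of $\pi^{-1}(A)$ with the members $S\in\mathcal S$ which contain $A$, and complete each by a class over every line of $S\setminus\{A\}$. A line outside $P$ is needed $q^2$ times, so each class over it can be used exactly once. This is a parallelism.

Next apply Lemma~\ref{lem:E} to each $\pi^{-1}(A)$, with a special spread which contains $X$. The union of these is the special spread of $V$. The spreads which contain $X$ are combined, one from each $A$, into $q^2+q$ spreads of $V$. Match the other $q^2(q^2+q)$ spreads of $\pi^{-1}(A)$ with the pairs $(S,j)$, where $A\in S\in\mathcal S$ and $1\le j\le q^2$. Complete each by the $j$th class over every line of $S\setminus\{A\}$. Every class over a line outside $P$ is used $q^2$ times, and property E follows.
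\end{proof}

A two-dimensional space has property E trivially. By induction we obtain

\begin{theorem}\label{thm:lines}
For every $q$ and every even $n$, $\cG_q(n,2)$ can be partitioned into spreads.
\end{theorem}
\begin{cor}
$\PG(d,q)$ has a 1-parallelism if and only if $d$ is odd.
\end{cor}

\section{A recursive construction for all parameters}
\label{sec:all}

Let $\mathcal M$ be the set of the $\lambda=q^{k(k-1)}$ maps $f(u)=\sum_{i=1}^{k-1}f_iu^{q^i}$, $f_i\in F$. As in the Delsarte--Gabidulin codes~\cite{Del,Gab}, counting roots shows that a nonzero $f\in\mathcal M$ has a kernel of dimension at most $k-2$, and at most $k-3$ if $f_1=0$.

\begin{lemma}\label{lem:2k}
There are spreads $T_f$ of $F^2$, $f\in\mathcal M$, with the following properties. Each block of $T_f$ meets $X=0\times F$ in at most one point. The graph of $f$ is in $T_f$ and in no other $T_{f'}$. The spreads form $q$ sets of $\lambda/q$ pairwise disjoint spreads.
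\end{lemma}
\begin{proof}
The block $W=\{(u^q-u,u):u\in F\}$ is scattered, since $u^{q-1}$ determines $u\F_q$. It meets $X$ and is disjoint from $F\times0$. Split $F$ into $q$ parts of size $q^{k-1}\le K$. Choose $\gamma:F\to F^*$ which maps the elements of each part into distinct cosets of $\F_q^*$. Let $T_f$ be the image of $\D_{F^2}+\tau_W$ under $(u,v)\mapsto(u,\gamma(f_1)v+f(u))$.

The blocks of $T_f$ disjoint from $X$ are graphs of maps $au+f(u)$, with $a=0$ among them. Each of these determines $f$. The other blocks are indexed by $b\in F^*/\F_q^*$. Such a block meets $X$ in $0\times\gamma(f_1)b\F_q$, and its first coordinates form $bH$, where $H$ is the kernel of the trace. The hyperplanes $bH$ are distinct.

Suppose that $T_f$ and $T_{f'}$ share such a block and that $f_1,f'_1$ are in the same part. Then $b$ is the same for both, and hence $f_1=f_1'$. Moreover $(f-f')(bH)\subseteq\gamma(f_1)b\F_q$, so the kernel of $f-f'$ has dimension at least $k-2$. Thus $f=f'$.
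\end{proof}

\begin{theorem}\label{thm:all}
If $k\mid n$ and $n>k$, then $\cG_q(n,k)$ contains $q^{(k-1)(n-k)-1}$ pairwise disjoint spreads. This number exceeds $R_n/(4q)$.
\end{theorem}
\begin{proof}
We construct by induction $q^{(k-1)(n-k)}$ spreads which form at most $q$ sets of pairwise disjoint spreads. Each spread will have a \emph{marked} block which is in no other spread, and two marked blocks will meet in dimension at most $k-2$. The case $n=k$ is trivial.

Given such a family in $Y$, let $V=X\oplus Y$ with $\dim X=k$. For each spread $S$, with marked block $A$, and each $f\in\mathcal M$, place $T_f$ on $\pi^{-1}(A)$ and mark the graph of $f$. Complete it by a class over each other block of $S$. Divide the pairs $(S,f)$ into $q$ sets according to the set of $T_f$ in Lemma~\ref{lem:2k}. Within one set, an unmarked block of $Y$ is needed at most $q\cdot\lambda/q=\lambda$ times, so we can use distinct classes over it.

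The shadow of a block of $T_f$ is a subspace of $A$ of dimension at least $k-1$, and hence determines $A$. So the spreads in each set are pairwise disjoint, and a marked block is in only one spread. Two marked blocks meet in dimension at most $k-2$, by the bound on kernels if their shadows are equal and by induction otherwise. Finally, take the largest of the $q$ sets.
\end{proof}
\begin{cor}
If $t+1$ divides $d+1$ and $d>t\ge 1$, then $\PG(d,q)$ has $q^{t(d-t)-1}$ pairwise disjoint $t$-spreads.
\end{cor}

\section{A decomposition into switches}
\label{sec:trades}

Let $V=X\oplus Y$, where $X$ and $Y$ are $F$-spaces. We allow $X=0$. Let $N$ be the number of points of $Y$. The \emph{load} of a family of signed sums is the maximum, over the points $p$ of $Y$, of the total number of terms whose shadow contains $p$.

\begin{lemma}\label{lem:dec}
Let $(z_i)$ be a family of signed sums of transversal blocks, of load at most $h$, where $h\ge1$. Suppose that each $z_i$ has at most $s$ terms, where $1\le s\le q^y/Q^8$, and that $\partial z_i$ takes only the values $0$ and $1$. Put $L=2+Q^{17}h/R_y$. Then we can write
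\[
z_i=I_i-J_i+\sum_j\sigma_{ij},
\]
using only transversal blocks, so that the following hold.
\begin{enumerate}
\item[(a)] $I_i$ and $J_i$ are partial spreads of size at most $Q^2s$. For each $i$, the $\sigma_{ij}$ are at most $Qs$ switches with $2K$ terms each. Each term of $z_i$ appears, with its sign, in one $\sigma_{ij}$. All other terms on the right cancel in pairs; each pair is called a \emph{new block}.
\item[(b)] The map $\pi$ is injective on the points of each $\sigma_{ij}$. It sends the points of $J_i$ into distinct cells, which meet no shadow of a term of $z_i$.
\item[(c)] The new blocks have load at most $Q^{13}h$, and each block of $Y$ is the shadow of at most $L$ of them.
\item[(d)] Suppose that $X\ne0$, that $L\le\lambda/Q^3$, and that at most $\lambda/Q^3$ classes over each block of $Y$ are forbidden. Then the new blocks can be taken from distinct classes which are not forbidden.
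\end{enumerate}
In particular $\partial(I_i-J_i)=\partial z_i$, and $I_i-J_i$ is a switch if $z_i$ is a trade.
\end{lemma}

\begin{proof}
Let $\psi:\F_q^k\otimes\F_q^k\to V$ be a linear map which sends the $K^2$ points $\langle a\otimes b\rangle$ to distinct points. We call their images a \emph{grid}. Its $K$ \emph{rows} $\psi(a\otimes\F_q^k)$, minus its $K$ \emph{columns} $\psi(\F_q^k\otimes b)$, form a switch. In each grid we prescribe a \emph{root}, which is either one row, or one row and one column. The other points, rows, and columns are \emph{new}. We require:
\begin{quote}
$(*)$ The new points of all the grids of $z_i$ have shadows which are points in distinct cells, and these cells meet no shadow of a term of $z_i$.
\end{quote}

\emph{The two rounds.} In the first round, for each term $\pm W$ of $z_i$, take a grid whose root is the row $W$, and subtract $\pm(\text{rows}-\text{columns})$ from $z_i$. Call the points of the original terms \emph{old}. Each column has exactly one old point, and the new rows have none. At each old point $p$, pair the positive columns with the negative ones. One positive column is left over if $\partial z_i(p)=1$, and none otherwise.

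In the second round, for each pair $+U,-U'$, take a grid whose root is the row $U$ and the column $U'$, and subtract $\text{rows}-\text{columns}$. By $(*)$ the shadows of $U$ and $U'$ share only $\pi(p)$, so $\pi$ is injective on $U+U'$.

In what remains, each new point is in exactly one positive and one negative term. An old point is in at most one term, which is positive. So the remainder is a difference $I_i-J_i$ of partial spreads, and $J_i$ has only new points. There are at most $s+sK/2\le sK$ grids, with at most $sK^3$ points. This gives (a) and (b).

\emph{Choosing the grids.} Consider one round, for all $i$ together. Suppose that each point of $Y$ is the shadow of a point of at most $h'$ roots, where $h'\ge1$. There are then at most $h'N/K$ roots, and we treat them in turn. A point of $Y$ is \emph{full} if it is already the shadow of at least $Q^5h'$ new points of this round. A block of $Y$ is \emph{full} if it is already the shadow of at least $Q^{10}h'/R_y$ new blocks of this round. We never give a new point or a new block a full shadow.

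Thus each point of $Y$ is in the shadow of at most $h'+Q^5h'+1\le2Q^5h'$ grids, and of at most $4Q^5h'$ new blocks. At most a fraction $K/Q^5$ of the points is full. At most a fraction $4/Q^5$ of the blocks through any point is full, and so the same holds for all blocks.

The root prescribes $\psi$ on a subspace $T$, which is $e\otimes\F_q^k$ or $e\otimes\F_q^k+\F_q^k\otimes e$ for a fixed $e\neq0$. The map $\pi\psi$ is injective on $T$. Extend $\psi$ uniformly at random. A tensor $u$ which represents a new point is not in $T$, so $\psi(u)$ is uniform in $V$. We bound the probabilities of the possible failures.
\begin{itemize}
\item Some $\pi\psi(u)$ is zero or lies in one of the at most $sK^3$ cells already excluded by $(*)$. This has probability at most $sK^5Q/q^y\le1/16$.
\item Two new points $u,u'$ are sent into one cell. If they are independent modulo $T$, their images are independent. Otherwise we may scale so that $u'=u+w$ with $0\ne w\in T$, and the event forces $\pi\psi(u)\in F\pi\psi(w)$. The total probability is at most $K^4Q/q^y\le1/16$.
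\item A new point has a full shadow. This has probability at most $K^3/Q^5\le1/16$.
\item A new block has a full shadow. A new row or column has at most one prescribed point. Given that it is a transversal block, it is uniform among those through this point, or among all of them if there is no such point. So the probability is at most $8K/Q^5\le1/16$.
\item In the setting of (d), a new block is in a forbidden or previously used class. Given its shadow, its class is uniform, since each class over that shadow has exactly one block through a prescribed point. So the probability is at most $4K/Q^3\le1/4$.
\end{itemize}
Hence a suitable $\psi$ exists. The blocks of one grid have distinct shadows. We may take $h'=h$ in the first round and $h'=Q^6h$ in the second, and (c) and (d) follow.
\end{proof}

\section{Spreads with prescribed multiplicities}
\label{sec:mult}

In this section we work in one $F$-space $Y$ of dimension $y$, and Lemma~\ref{lem:dec} is used with $X=0$. Let $G=NR_y/K\le Q^y$ be the number of blocks, and put $M=Kq^{k-1}$. We assume that $\delta$ satisfies
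\begin{equation}\label{eq:delta}
q^{-y/4}\le\delta\le(yQ)^{-\kappa_0},
\end{equation}
where $\kappa_0\ge10$ is a sufficiently large absolute constant. All constants in the $O(\cdot)$ notation are absolute and independent of $\kappa_0$.

A family of signed sums is \emph{bounded} if each member has at most $(yQ)^{O(1)}$ terms and each block occurs at most $(yQ)^{O(1)}$ times in the whole family. Its load is then at most $(yQ)^{O(1)}R_y$. So Lemma~\ref{lem:dec} writes each member of a bounded family of trades as a sum of switches, and all these switches together form a bounded family.

\begin{lemma}\label{lem:bounded}
\begin{enumerate}
\item[(a)] There is a bounded family of switches $\sigma$ such that for every trade $e$ we have $Me=\sum a_\sigma\sigma$ with integers $0\le a_\sigma\le\|e\|$.
\item[(b)] If an integer function $\mu$ on the blocks is $F^*$-invariant and $\partial\mu\equiv0\pmod M$, then $\mu$ is congruent modulo $M$ to the sum of a bounded family of switches.
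\item[(c)] A partial spread $P$ with $|P|\le q^{y/4}$ is contained in a spread $S$ such that $S-\D_Y$ is the sum of a bounded family of switches.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For each block $W$ choose, independently and uniformly, a $(k+1)$-dimensional space $W^+\supset W$. By symmetry, a given block lies in $(q^{k+1}-1)/(q-1)\le Q^2$ of these spaces on average. By Chernoff's bound we can fix a choice in which every block lies in at most $2(yQ)^2$ of them. For a point $p$ of $W$ put
\[
\omega(W,p)=K\sum_{p\subset U\subset W^+}U-\frac{q^{k-1}-1}{q-1}\sum_{U\subset W^+}U ,
\]
where $U$ ranges over blocks. In $W^+$ a point is in $K$ blocks and two points are in $(q^{k-1}-1)/(q-1)$ blocks. Hence $\partial\omega(W,p)$ is $M$ at $p$ and $0$ elsewhere.

On every sufficiently large vertex set there is a 10-regular graph in which each set of $j$ vertices, with $j$ at most half of the total, is left by at least $j$ edges~\cite{Bol}. Put such a graph $\Gamma_p$ on the blocks through each point $p$. The trades
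\[
MW-\sum_{p\subset W}\omega(W,p)\qquad\text{and}\qquad \omega(W,p)-\omega(W',p)\quad(WW'\in\Gamma_p),
\]
together with their negatives, form a bounded family. Subtract from $Me$ the trades of the first kind with coefficients $e(W)$. What is left is $\sum_p\sum_{W\ni p}e(W)\omega(W,p)$. The values of $e$ on the vertices of $\Gamma_p$ sum to zero. By the max-flow min-cut theorem they are the net outflows of an integer flow with at most $\|e\|$ on each edge. This expresses what is left by trades of the second kind. Now write each trade as a sum of switches.

(b) The residue of $\mu$ in $\{0,\dots,M-1\}$ is a sum of $F^*$-orbits $O_j$. In $\sum_j\widehat O_j$ the multiplicity of each cell is a multiple of $M$, and is at most $MR_y$. Divide the terms of the sums $\widehat O_j$ into bundles of $M$ equal cells. Apply Lemma~\ref{lem:dec}, with $h=R_y$, to the family which has a one-term sum $W$ for each bundle of copies of $W$. Replace all the terms of the bundle by the resulting $I-J$. This turns $\widehat O_j$ into a sum $O'_j$ with $\partial O'_j=\partial O_j$, and $\sum_j O_j'\equiv0\pmod M$. The trades $O_j-O_j'$ form a bounded family whose sum is congruent to $\mu$. Write them as sums of switches.

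(c) Let $P'$ be the set of cells which meet a block of $P$. Apply Lemma~\ref{lem:dec} to $P'-P$, with $h=2$. By part (b) of that lemma, $J$ is scattered, and the spread $\D_Y+\sum_{W\in J}\tau_W$ contains the disjoint union $J\cup P'$. Replace $J\cup P'$ by $I\cup P$. This last change equals $-\sum_j\sigma_j$.
\end{proof}

\begin{lemma}\label{lem:random}
Let $P$ be a partial spread with $|P|\le Q^2q^{y/4}$. In each of the following settings there is a random spread $S\supseteq P$ which has the stated property and satisfies $\Pr(U\in S)\le5/R_y$ for every block $U\notin P$.
\begin{enumerate}
\item[(a)] Let $\mathcal J$ be a family of partial spreads of size at most $D=(yQ)^{O(1)}$, with each block in at most $D$ of them. Then some members of $\mathcal J$ are \emph{placed} in $S$, as subsets disjoint from each other and from $P$. A member which shares no point with $P$ is placed with probability at least $1/(8D^2K^2R_y)$.
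\item[(b)] Let $f$ be a real function on the blocks with $\partial f=0$ and $\|f\|\le1/(4K^2)$. Then $\Pr(U\in S)=(1+f(U)+O(\delta))/R_y$ for each block $U$ which shares no point with $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Transport the $F$-structure of $Y$ by a uniformly random $g\in\mathrm{GL}_y(q)$. Unless stated otherwise, cells, multiples, and scattered sets refer to the transported structure. We use three observations.
\begin{enumerate}
\item[(i)] A given block is a cell with probability $1/R_y$.
\item[(ii)] For blocks $U\ne W$, the probability that $W$ is scattered and $U$ is a multiple of $W$ is at most $2K/G$. Indeed, $U$ must be disjoint from $W$, all such blocks are equally likely, and there are at least $G/2$ of them.
\item[(iii)] Let $U$ be $0$ or a block, and condition on $g^{-1}|_U$. A given set of at most $Q^4q^{y/4}$ points outside $U$ is scattered with probability at least $1-\delta$.
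\end{enumerate}
For (iii), let $v,v'$ span two of the points. If they are independent modulo $U$, then given $g^{-1}v$, the vector $g^{-1}v'$ is uniform outside a space of dimension at most $k+1$. Otherwise we may take $v'=v+u$ with $0\ne u\in U$. Then a common cell forces $g^{-1}v\in Fg^{-1}u$, in the original structure. In both cases a common cell has probability at most $2Q/q^y$. Finally, $2Q^9q^{-y/2}\le\delta$.

Let $\mathcal E$ be the event that $P$ is scattered. In both parts $S$ is defined conditionally on $\mathcal E$.

(a) Select each member of $\mathcal J$ independently with probability $\theta=1/(4D^2K^2R_y)$. Place a selected member $J$ if it shares no point with $P$, the union $P\cup J$ is scattered, and no cell meets both $J$ and another selected member. The union of $P$ and the placed members is scattered. Let $S$ be the spread given by Lemma~\ref{lem:andre}.

The cells which meet $J$ have at most $DK^2$ points, and each point is in at most $DR_y$ members. So another selected member meets these cells with probability at most $1/4$. By (iii), a member which shares no point with $P$ is placed with probability at least $\theta/2$. By (i) and (ii), for $U\notin P$,
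\[
\Pr(U\in S)\le\frac2{R_y}+D\theta+\frac{4K}{G}\bigl(|P|+\theta DG\bigr)\le\frac5{R_y}.
\]

(b) Fix a maximal scattered partial spread $\mathcal W$ for the original structure, with its switches $\tau_W$. At least half of all blocks are scattered, and each of these contains one of the $K^2|\mathcal W|$ points of the cells which meet $\mathcal W$. Hence $K^3|\mathcal W|/N\ge1/2$, and $\eta=K|\mathcal W|/N$ is at least $1/(2K^2)$. Given $g$, obtain $S^\circ$ from $g\D_Y$ by performing each switch $g\tau_W$, $W\in\mathcal W$, with probability $\frac12+f(gW)/\eta$.

The switch $\tau_W$ consists of $+W$, of $K-1$ positive terms disjoint from $W$, and of $K$ negative terms which meet $W$ in a point. The group is transitive on ordered pairs of blocks with a given dimension of intersection. Therefore
\[
\Pr(U\in S^\circ)=\frac{1+f(U)+(K-1)f_0-Kf_1}{R_y},
\]
where $f_j$ is the average of $f$ over the blocks which meet $U$ in dimension $j$. Now $f$ sums to zero over the blocks through any point, and hence over all blocks. At most a fraction $K^2/N$ of all blocks meets $U$. At most a fraction $K^2/N$ of the blocks through a point of $U$ has a second point of $U$. So $f_0,f_1=O(K^2/N)$, and $\Pr(U\in S^\circ)=(1+f(U)+O(\delta))/R_y$.

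On $\mathcal E$, undo those performed switches $g\tau_W$ which cover a point of $P$. Then perform the switches of Lemma~\ref{lem:andre} for the blocks of $P$, and call the result $S$. By (ii), this last step inserts a given $U\notin P$ with probability $O(K|P|/G)=O(\delta^2/R_y)$. Apart from this, $U$ can be in $S^\circ$ or in $S$ only if $g^{-1}U$ is in $\D_Y$ or is a term of some $\tau_W$, $W\in\mathcal W$. That event has probability at most $2/R_y$, which gives the bound $5/R_y$.

Suppose that $U$ shares no point with $P$, and condition on a value of $g^{-1}|_U$ for which that event holds. The status of $U$ is affected only if $\mathcal E$ fails, or if $U$ is a term of some $g\tau_W$ and one of the $K^2$ points of this switch is in $P$. By (iii), and since $g^{-1}$ maps each point of $P$ uniformly outside $g^{-1}U$, this has probability $O(\delta)$. Dividing by $\Pr(\mathcal E)\ge1-\delta$ completes the proof.
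\end{proof}

\begin{theorem}\label{thm:mult}
Assume \eqref{eq:delta}. Let $\mu$ be an $F^*$-invariant integer function on the blocks of $Y$, with $\partial\mu=r$ at every point. Suppose that $\ell=r/R_y\ge\delta^{-3}$ and $\|\mu-\ell\|\le\delta\ell$. Let $P_1,\dots,P_r$ be partial spreads of size at most $q^{y/4}$. Suppose that each block is in at most $\delta\ell$ of them, and that each point is covered by at most $q^{-y/2}r$ of them. Then there are spreads $S_i\supseteq P_i$ with $\sum_iS_i=\mu$.
\end{theorem}
\begin{proof}
Write $r=Mr'+r_0$ with $0\le r_0<M$. Choose $S_1,\dots,S_{r_0}$ by Lemma~\ref{lem:bounded}(c), and apply Lemma~\ref{lem:bounded}(b) to $\mu-r_0\D_Y$. We obtain a bounded family $\Sigma_0$ of switches and an integer function $\mu'$ with
\begin{equation}\label{eq:mod}
\mu-\sum_{i\le r_0}S_i=\sum_{\sigma\in\Sigma_0}\sigma+M\mu' .
\end{equation}
Here $\partial\mu'=r'$, and $\|\mu'-r'/R_y\|\le\delta\ell$ because $\delta\ell\ge\delta^{-2}$. Let $\Sigma_1$ be the family of Lemma~\ref{lem:bounded}(a). Let $\mathcal J$ consist of the negative parts of the switches of $\Sigma_0$ and $\Sigma_1$, one for each switch. It satisfies the hypothesis of Lemma~\ref{lem:random}(a).

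Each remaining $P_i$ shares a point with at most $Kq^{-y/4}r\le r'/(2M)$ others. By Lemma~\ref{lem:hall} they form $r'$ groups of $M$ partial spreads, no two in a group sharing a point. We choose one spread for each group, containing the union of the group. Put $r_1=\lfloor r'/(100K^2)\rfloor$ and $r_2=r'-r_1$.

For the first $r_1$ groups use Lemma~\ref{lem:random}(a), independently, and let $\nu_1$ be the sum of the spreads. Then $\mathbb E\nu_1(U)\le5r_1/R_y+\delta\ell$. A member of $\mathcal J$ shares a point with at most $DKq^{-y/2}r\le r_1/2$ groups. By Chernoff's bound and a union bound over at most $(D+1)G$ events, we can fix an outcome in which $\nu_1\le6r_1/R_y$ and every nonempty member of $\mathcal J$ is placed at least
\begin{equation}\label{eq:supply}
\frac{r_1}{32D^2K^2R_y}\ge\frac{\ell}{(yQ)^{O(1)}}
\end{equation}
times.

Define $f$ by $\mu'-\nu_1=(1+f)r_2/R_y$. Then $\partial f=0$ and $\|f\|\le6r_1/r_2\le1/(4K^2)$. For the other $r_2$ groups use Lemma~\ref{lem:random}(b), independently, and let $\nu_2$ be the sum of the spreads. A block $U$ belongs to at most $\delta\ell$ groups, and it shares a point with at most $Kq^{-y/2}r\le\delta r$ groups. Hence $\mathbb E\nu_2(U)=\mu'(U)-\nu_1(U)+O(\delta\ell)$. A deviation of $\delta\ell$ from the mean has probability at most $2e^{-\delta^2\ell/3}<1/G$. So we can fix an outcome in which the trade $e=\mu'-\nu_1-\nu_2$ has $\|e\|=O(\delta\ell)$.

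Give each of the $M$ indices of a group its own copy of the spread of the group. By \eqref{eq:mod} and Lemma~\ref{lem:bounded}(a), the difference between $\mu$ and the sum of all the $r$ spreads is
\[
\sum_{\sigma\in\Sigma_0}\sigma+Me=\sum_{\sigma\in\Sigma_0}\sigma+\sum_{\sigma\in\Sigma_1}a_\sigma\sigma,\qquad 0\le a_\sigma\le\|e\| .
\]
For large $\kappa_0$ these coefficients are smaller than \eqref{eq:supply}. Perform each switch the required number of times, at placed copies of its negative part. These copies are disjoint from each other and from the $P_i$, so the result is as required.
\end{proof}

\section{A construction for $n\ge m_0k$}
\label{sec:main}

Let $V=X\oplus Y$, where $X$ and $Y$ are $F$-spaces of dimensions $x=k\lfloor n/(\kappa_1k)\rfloor$ and $y=n-x$. Put
\[
\Lambda=q^x,\qquad\lambda=\Lambda^{k-1},\qquad R=R_n,\qquad h=R/q^y,\qquad\delta=\Lambda^{-1/3}.
\]
We write $a\lesssim b$ if $a\le\Lambda^{O(1)}b$, with an absolute exponent which is independent of $\kappa_1$. Finitely many such estimates occur, and $q^y\ge\Lambda^{\kappa_1-1}$. We choose the constant $\kappa_1$ so large that all the factors $\Lambda^{O(1)}$ below are at most $q^{y/4}$. We then choose $m_0$ so large that $n\ge m_0k$ implies
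\[
x\ge\frac n{2\kappa_1}\ge3\kappa_0(k+\log_2n).
\]
Neither choice depends on $q$ or $k$. Now $\Lambda\ge(nQ)^{3\kappa_0}$, condition \eqref{eq:delta} holds, and $h\ge1$.

The $R$ spreads will be indexed by \emph{colours}. We first colour the blocks which meet $X$. Then we prepare switches which insert these blocks and repair the errors that this causes. Theorem~\ref{thm:mult} supplies spreads in which all the switches can be performed.

A $j$-dimensional subspace, $j\geq1$, is in at most $R(Q/q^n)^{j-1}$ blocks. A point outside $X$ is in $\lambda R_y$ transversal blocks. So the number of blocks through it which meet $X$ is
\[
\Delta=R-\lambda R_y\lesssim h .
\]
In particular $R\le2\lambda R_y$, and hence $h/R_y\le2\lambda/q^y$ and $\Delta/R_y\le\lambda/\Lambda$.

A family of signed sums of transversal blocks, or of blocks of $Y$, is \emph{sparse} if each member has $\lesssim1$ terms and the load is $\lesssim h$. When Lemma~\ref{lem:dec} is applied to a sparse family, its output is sparse and
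\begin{equation}\label{eq:L}
L\le3\lambda/\Lambda .
\end{equation}

\begin{lemma}\label{lem:cores}
The blocks which meet $X$ can be partitioned into partial spreads $C_1,\dots,C_R$, each of which covers $X$, with the following properties.
\begin{enumerate}
\item[(a)] The colours form \emph{batches} of size at most $K$, and the union of the $C_c$ over a batch is $F^*$-invariant.
\item[(b)] There is a sparse family $(u_c)$ of signed sums of transversal blocks with $\partial u_c=\partial(C_c-\D_X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A block which meets $X$ is \emph{ordinary} if it is scattered and has only one point in $X$. Otherwise it is \emph{exceptional}. An exceptional block contains either a line of $X$, or a point of $X$ and a line of a cell outside $X$. There are at most $Qq^n$ lines inside cells. So the number $b$ of exceptional blocks satisfies $b\lesssim R/q^n\le h$.

The $F^*$-orbit of an ordinary block partitions $K$ cells. Exactly one of these is in $X$, and we call it the \emph{base} of the orbit. Each cell of $X$ is the base of at least $R-b$ ordinary orbits. Two orbits of blocks meeting $X$ \emph{conflict} if they cover a common point outside $X$. An orbit conflicts with at most $K^2\Delta\lesssim h$ others.

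For each exceptional orbit $O$ form a batch of $|O|$ colours, one for each of its blocks. On a cell $Z$ of $X$ the function $\partial O$ has a constant value $j_Z\le|O|$. For each $Z$ add $|O|-j_Z$ unused ordinary orbits with base $Z$, so that no two orbits of the batch conflict. This can be done greedily, since only $\lesssim h$ choices are ever excluded. For each point $p$ of $X$, give the added blocks through $p$ those colours of the batch which do not yet cover $p$, one colour each. Every colour is now a partial spread which covers $X$.

Each point of $X$ has been covered $b$ times. So each cell of $X$ is the base of exactly $R-b$ unused orbits. By Lemma~\ref{lem:hall} these form $R-b$ sets without conflicts, each with one orbit for every base. The union of each set is a colour, which is a batch by itself. This proves (a).

For these last colours let $u_c$ be the sum of the cells outside $X$ which $C_c$ covers. These sums have load at most $\Lambda\Delta$. For each of the other $b$ colours apply Lemma~\ref{lem:dec} to the single sum $C_c-\D_X$, with the identity map of $V$ as the projection, and put $u_c=I-J$. By part (b) of that lemma, $J$ covers no point of $X$. Since $\partial u_c$ vanishes on $X$, neither does $I$. These $b$ sums have $\lesssim1$ terms each and $\lesssim h$ terms in total.
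\end{proof}

\begin{lemma}\label{lem:rho}
There is an $F^*$-invariant integer function $\rho$ on the blocks of $Y$ with $\partial\rho=\Delta$ and $0\le\rho\le2Q\lambda/\Lambda$.
\end{lemma}
\begin{proof}
Identify $Y$ with $\F_{q^y}$. Each orbit of $\F_{q^y}^*$ on the blocks covers all points equally often, and at most $K$ times. Run cyclically through these orbits and add them as long as the points are covered at most $\Delta$ times. Finish with fewer than $K$ copies of $\D_Y$. Then $\rho\le\Delta/R_y+1+K$.
\end{proof}

For each block $A$ of $Y$ take $\rho(A)$ additional copies of a class over $A$, and call them \emph{extra classes}. Together with the original classes, we now have $\mu(A)=\lambda+\rho(A)$ classes over $A$, and $\partial\mu=R$. Below, $E$ ranges over the extra classes. The \emph{footprint} of a switch is the set of shadows of the transversal blocks in its negative part.

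\begin{lemma}\label{lem:switches}
There is a family of switches in $V$ whose sum is $\sum_c(C_c-\D_X)-\sum_EE$, with the following properties.
\begin{enumerate}
\item[(a)] For each colour $c$ there is one switch $\alpha_c$ whose negative part contains $\D_X$. All other blocks in negative parts are transversal.
\item[(b)] Each footprint is a partial spread. The footprints form a sparse family, and each block of $Y$ is in at most $5Q\lambda/\Lambda$ of them.
\item[(c)] For each switch and each $A$ in its footprint, one of the $\mu(A)$ classes over $A$ is \emph{reserved}. It contains all the blocks of the negative part which have shadow $A$. No class is reserved twice.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $c$ take the sum of the cells of $Y$ which meet the shadow of a block of $C_c$. These sums form a sparse family, of load at most $K\Lambda\Delta$. Apply Lemma~\ref{lem:dec} to them inside $Y$, and let $H_c$ be the positive partial spread which it gives. Then $H_c$ covers the shadows of the blocks of $C_c$. The family $(H_c)$ is sparse, and each block is in at most $3\lambda/\Lambda$ of its members. Choose a different original class over $A$ for each pair $(c,A)$ with $A\in H_c$. Let $B_c$ be the union of the classes chosen for $c$.

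We now apply Lemma~\ref{lem:dec} three times in $V$. Each time we forbid the classes of the $B_c$ and the classes of all earlier new blocks of $V$. By \eqref{eq:L}, at most $12\lambda/\Lambda\le\lambda/Q^3$ classes over any block are involved, so part (d) applies.

\emph{First application.} Use the sums $B_c-u_c$ and the extra classes $E$. This family is sparse. The function $\partial(B_c-u_c)$ takes only the values $0$ and $1$, since $B_c$ covers all the points of $C_c$ outside $X$. Denote the resulting partial spreads by $I_c,J_c$ and $I_E,J_E$, and put
\[
\alpha_c=(C_c+I_c)-(\D_X+B_c+J_c),\qquad \alpha_E=I_E-(E+J_E).
\]
These are trades. By Lemma~\ref{lem:dec}(b), their negative parts and their footprints are partial spreads. So the positive parts are partial spreads as well, and we have switches.

Add the sums $I_c-J_c-B_c$ over each batch. Write $\rho$ as a sum of $F^*$-orbits, and add the sums $I_E-J_E$ over each orbit. We obtain a sparse family $(w_i)$ with
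\begin{equation}\label{eq:alpha}
\sum_c\alpha_c+\sum_E\alpha_E=\sum_c(C_c-\D_X)-\sum_EE+\sum_iw_i .
\end{equation}
We have $\partial(I_c-J_c-B_c)=-\partial u_c$ and $\partial(I_E-J_E)=\partial E$. Hence each $\partial w_i$ is constant on the cells of $V$ and zero on $X$. At a point outside $X$, the sum of all the $\partial w_i$ is $-\Delta+\Delta=0$. Therefore $(\widehat w_i)$ is a sparse family of sums of transversal cells, and $\sum_i\widehat w_i=0$.

\emph{Second application.} Divide the terms of the sums $\widehat w_i$ into pairs $+W,-W$. Use a one-term sum $W$ for each pair, and replace $W$ in both terms by the resulting $I-J$. This turns $\widehat w_i$ into a sum $w_i'$, with $\partial w_i'=\partial w_i$ and $\sum_iw_i'=0$.

\emph{Third application.} Use the sparse family of trades $w_i'-w_i$. It is decomposed into switches whose sum is $-\sum_iw_i$. By \eqref{eq:alpha}, these switches together with the $\alpha_c$ and the $\alpha_E$ have the required sum.

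Consider the blocks in the negative parts, other than those of $\D_X$, the $B_c$, and the $E$. They are the blocks of the $J_c$ and $J_E$, the blocks of the $I_c$ and $I_E$ (the positive terms of the $w_i$), and the new blocks of the second and third applications. So they are new blocks, and each of them occurs in a negative part exactly once. Reserve their classes, the classes of the $B_c$, and the extra classes. This gives (c). The footprints of the last switches are partial spreads by Lemma~\ref{lem:dec}(b). At most $(12+2Q)\lambda/\Lambda\le5Q\lambda/\Lambda$ classes over any block are reserved, and (b) follows.
\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $m_0$ such that $\cG_q(n,k)$ can be partitioned into spreads whenever $q$ is a prime power, $k\mid n$, and $n\ge m_0k$.
\end{theorem}
\begin{proof}
Take the nonempty switches of Lemma~\ref{lem:switches}. Since the footprints are sparse, there are $\lesssim hq^y=R$ switches, and each footprint shares a point with $\lesssim h$ others. Give $\alpha_c$ the colour $c$, and colour the other switches one at a time. At each step at least $R/2$ colours have at most twice the average number of switches. Fewer than $R/2$ colours have a footprint which shares a point with the current one. So we can arrange that each colour has $\lesssim1$ switches, whose footprints share no point. Let $P_c$ be the union of the footprints of colour $c$.

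Apply Theorem~\ref{thm:mult} with $r=R$ and $\mu=\lambda+\rho$. Here $\ell=\lambda+\Delta/R_y\ge\Lambda=\delta^{-3}$. Both $\|\mu-\ell\|$ and the number of the $P_c$ which contain a given block are at most $5Q\lambda/\Lambda\le\delta\ell$. Also $|P_c|\lesssim1$, and each point is covered by $\lesssim R/q^y$ of the $P_c$. So all the hypotheses hold, and we obtain spreads $S_c\supseteq P_c$ of $Y$ with $\sum_cS_c=\mu$.

For each $A$, distribute the $\mu(A)$ classes over $A$ among the $\mu(A)$ colours with $A\in S_c$, one to each. Give each reserved class to the colour of its switch. This is consistent, because no class is reserved twice and the footprints within a colour are disjoint. The classes of colour $c$, together with $\D_X$, form a spread $T_c$ of $V$. If $\mathcal T$ is the set of all transversal blocks, then
\[
\sum_cT_c=R\,\D_X+\mathcal T+\sum_EE .
\]
The negative parts of the switches of colour $c$ are disjoint subsets of $T_c$. Perform all the switches. By Lemma~\ref{lem:switches}, the sum of the resulting $R$ spreads is $\mathcal T+\sum_cC_c$. Thus every block of $V$ occurs exactly once.
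\end{proof}

\begin{cor}
If $t+1$ divides $d+1$ and $d+1\ge m_0(t+1)$, then $\PG(d,q)$ has a $t$-parallelism for every prime power $q$.
\end{cor}

\section{Conclusions and open problems}
\label{sec:concl}

The maximum number of pairwise disjoint $t$-spreads in $\PG(d,q)$ is now known exactly for $t=1$. For every other $t$ it is known for all $q$ and all but at most $m_0$ admissible dimensions. We have not decided whether a parallelism always exists when $t\ge2$ and $2\le(d+1)/(t+1)<m_0$. In this range Theorem~\ref{thm:all} determines the maximum only up to a factor $4q$. The constant $m_0$ is effective, but it is large and we have not computed it. Three problems remain, of which the last seems the hardest.
\begin{enumerate}
\item Replace the factor $4q$ by an absolute constant.
\item Prove Theorem~\ref{thm:main} with a small explicit value of $m_0$.
\item Decide whether $\PG(2t+1,q)$ has a $t$-parallelism for all $t\ge2$ and all $q$.
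\end{enumerate}

\end{document}
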